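\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\sm}{sm}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\KL}{KL}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\question}[1]{\begin{center}\fbox{\parbox{0.88\textwidth}{\centering #1}}\end{center}}

\title{Matrix Games in Logarithmic Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How fast can a parallel computer find near-optimal strategies in an $n\times n$ zero-sum game with bounded payoffs? For constant accuracy, the multiplicative weights method runs for $O(\log n)$ rounds, each of depth $O(\log n)$. The resulting $O(\log^2 n)$ bound goes back at least to Grigoriadis and Khachiyan (1995). To our knowledge it has remained the best bound on circuit depth, on EREW PRAM time and on space, whereas the lower bound on depth is $\Omega(\log n)$.

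We close this gap. An $\e$-equilibrium can be computed by logspace-uniform Boolean circuits of fan-in two, size $\poly(n/\e)$ and depth $O(\e^{-1}\log(1/\e)\log n)$. For every fixed $\e$ the problem is therefore in $\mathsf{NC}^1$, and in deterministic logarithmic space. We also give a randomized EREW algorithm with optimal time $O(\log n)$ and work $O(n\log n)$.

The main step is to carry out $T$ rounds of multiplicative weights, with a small constant error per round, in depth $O(T+\log n)$. We overlap the rounds by keeping nested shortlists of the strategies that may be played in the near future. We then remove the randomness by giving the two players separate seeds and averaging their past play over expander neighborhoods that grow with its age.
\end{abstract}

\tableofcontents

\section{Introduction}

A matrix game is specified by $A\in[-1,1]^{n\times n}$. The row player chooses a distribution $x$, the column player chooses a distribution $y$, and the row player receives $x^\top Ay$. The pair $(x,y)$ is an \emph{$\e$-equilibrium} if
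\begin{equation}\label{eq:gap}
\gap(x,y):=\max_i\,(Ay)_i-\min_j\,(A^\top x)_j\le\e .
\end{equation}
Finding such a pair amounts to solving a linear program of bounded width up to additive error. This task underlies boosting, Lagrangian relaxation and the algorithmic uses of the minimax theorem in complexity theory \cite{AHK12}.

The standard solution is the multiplicative weights method \cite{FS99}, shown in Algorithm~\ref{alg:mw}. There $\sm(u)$ denotes the distribution with $\sm(u)_i\propto e^{u_i}$.

\begin{algorithm}[H]
\caption{\textsc{MultiplicativeWeights}$(A,\eta,T)$}\label{alg:mw}
\begin{algorithmic}
\For{$t=1$ to $T$}
\State $x^t\gets\sm\big(\eta\sum_{s<t}Ay^s\big)$ and $y^t\gets\sm\big(-\eta\sum_{s<t}A^\top x^s\big)$
\EndFor
\State \Return the averages of the $x^t$ and of the $y^t$
\end{algorithmic}
\end{algorithm}

For constant $\e$ it suffices to take $T=O(\log n)$. Each round has depth $O(\log n)$, so the problem can be solved in depth $O(\log^2n)$, and hence in space $O(\log^2 n)$. Grigoriadis and Khachiyan \cite{GK95} reached parallel time $O(\log^2n)$ with only $O(n\log n)$ work. On the other side, depth $\Omega(\log n)$ is necessary, since the value of a game can encode the OR of $n$ bits. This paper is about the gap between the two bounds.

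\question{Can matrix games be solved to constant accuracy in depth $O(\log n)$?\\ Can they be solved in logarithmic space?}

\paragraph{The two logarithms.} Neither factor of $\log^2n$ looks removable. A good strategy starts with weight $1/n$, and its weight grows by at most a constant factor per round. Oracle lower bounds confirm that methods of this type need logarithmically many rounds \cite{KY15}. Within a round, every coordinate of $Ay^t$ depends on all $n$ coordinates of $y^t$. Even if $y^t$ is replaced by one sampled column, choosing the sample and fetching its payoffs both take logarithmic depth. What remains possible is that the two costs need not multiply.

\question{Can $T$ rounds of multiplicative weights be carried out in depth $O(T+\log n)$?}

\paragraph{Our contribution.} We answer these questions positively, with deterministic algorithms.

\begin{thm}[Solving games; short form of Theorem~\ref{thm:main}]\label{thm:intro-main}
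An $\e$-equilibrium of an $n\times n$ game can be computed by logspace-uniform circuits of size $\poly(n/\e)$ and depth $O(\e^{-1}\log(1/\e)\log n)$. For fixed $\e$, the problem is in logspace-uniform $\mathsf{NC}^1$ and in deterministic logarithmic space.
\end{thm}

Theorem~\ref{thm:intro-main} follows from a simulation that does not need the game to be zero-sum.

\begin{thm}[Simulating the dynamics; short form of Theorem~\ref{thm:track}]
In depth $O(T\log(1/\e)+\log n)$ one can compute $T$ rounds of play in which every $x^t$ and every $y^t$ is within $\ell_1$ distance $\e$ of the multiplicative weights response to the play computed so far.
\end{thm}

The error is measured round by round. We do not approximate the exact trajectory, and the regret analysis does not require this.

Our circuits have polynomial size, but the exponent is a large constant that we have not tried to reduce. Randomization brings the work down to that of \cite{GK95}.

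\begin{thm}[Optimal time with $O(n\log n)$ work]\label{thm:pram}
For every fixed $\e>0$, a randomized EREW PRAM with $O(n)$ processors finds an $\e$-equilibrium in time $O(\log n)$, with probability at least $1-1/n$.
\end{thm}

Since many problems reduce to matrix games, Theorem~\ref{thm:intro-main} has further consequences. We record three.

\begin{cor}\label{cor:apps}
Fix $\e>0$.
\begin{enumerate}[label=(\textbf{\arabic*})]
\item Given linear inequalities $Cy\le b$ with $|C_{ij}-b_i|=O(1)$ that are satisfied by some distribution, a distribution violating each of them by at most $\e$ can be found in $\mathsf{NC}^1$.
\item An $\e$-coarse correlated equilibrium of a normal-form game with any number of players and payoffs in $[0,1]$ can be found in $\mathsf{NC}^1$.
\item Consider a succinct game whose pure strategies are $\ell$-bit strings and whose payoffs lie in $[-1,1]$ and are computable in space $O(\ell)$. Its value can be approximated to within $\e$ in space $O(\ell)$.
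\end{enumerate}
\end{cor}

\paragraph{Prior work.} The algorithm of \cite{GK95} takes expected time $O(\e^{-2}\log^2n)$ on an EREW PRAM with $O(n/\log n)$ processors. A second route to the same bound on depth and space is exhaustive search: Alth\"ofer \cite{Alt94} and Lipton and Young \cite{LY94} showed that there are near-optimal strategies that are uniform on $O(\e^{-2}\log n)$ pure strategies, and these take $O(\e^{-2}\log^2n)$ bits to write down. Later work improved the dependence on $\e$. Mirror prox \cite{Nem04} and optimistic multiplicative weights \cite{RS13,SALS15} use $O(\e^{-1}\log n)$ rounds. Karmarkar, O'Carroll and Sidford \cite{KOS26} recently reduced the number of matrix-vector products to $\e^{-2/3}$ times polylogarithmic factors. All of these methods pay logarithmic depth for each product, and we know of no earlier bound of $o(\log^2 n)$ on depth or space for arbitrarily small constant $\e$. Our dependence on $\e$ is not claimed to be optimal.

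\paragraph{Comparison to parallel boosting.} The closest earlier idea appears in work on the number of rounds of interaction with a weak learner \cite{KL24,LWY24,CHL24}. Lyu, Wu and Yang \cite{LWY24} use the fact that samples from the current distribution remain useful for several updates, so that oracle calls can be made in batches. The updates within a batch are still performed one after another. We use such look-ahead at all time scales at once, and we charge for every gate.

\paragraph{Origins of the techniques.} We sample by following a perturbed leader \cite{KV05}, in the form of priority sampling \cite{DLT07}, which Thorup \cite{Tho13} analyzed under pairwise independence. Grouping the past into blocks of doubling age is the device behind online multiplication \cite{FS74}. Averaging cumulative payoffs over a graph is standard in distributed optimization \cite{DAW12}. The principle that an expander step refreshes a seed, provided little information about the seed is retained, comes from pseudorandom generators for small space \cite{INW94,RR99}. Theorem~\ref{thm:pram} combines our circuits with the reweighting scheme of Clarkson \cite{Cla95}.

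\paragraph{Other related work.} Fortnow, Impagliazzo, Kabanets and Umans \cite{FIKU08} showed that additive approximation of succinct games is complete for promise-$\mathsf{S}_2^p$. Kalyanaraman and Umans \cite{KU07} used expander walks to find sparse equilibria and to play with little randomness. Algorithms of polylogarithmic depth are known for positive linear programs of unbounded width \cite{LN93} and for quantum games \cite{JW09,GW13}. Our results do not cover those two settings.

\section{Technical overview}

\paragraph{Model.} Circuits are Boolean, with fan-in two and unrestricted fan-out. Payoffs are fixed-point binary numbers, and output distributions have dyadic entries. A family of circuits is \emph{logspace-uniform} if each member can be printed in space logarithmic in its size bound. Rectangular games are made square by repeating strategies. In this section $\e$ is a constant, and the discussion is informal.

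\subsection{Constant depth per round}

To sample from $\sm(u)$, add suitable independent noise to each score $u_i$ and pick the leader. The number of strategies within distance $k$ of the leader is typically $2^{O(k)}$, and scores move by $O(1)$ per round. So $k$ rounds before round $t$, we can already name a \emph{shortlist} of $2^{O(k)}$ strategies that is likely to contain the winner of round $t$.

We keep such shortlists for $k=1,2,4,\dots,O(\log n)$. Passing from the list for $2k$ to the list for $k$ is a computation on $2^{O(k)}$ items. It has depth $O(k)$, and it can run in the background during the next $k/2$ rounds. Only the last step, which handles $O(1)$ items, has to wait for round $t-1$.

A background computation cannot look up a payoff in $A$, since this alone takes depth $\log n$. We therefore carry along the submatrix of $A$ for every pair of shortlists, and shrink it together with the lists. For a similar reason we store only clipped and rounded differences of scores.

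\subsection{Removing the randomness}

With pairwise independent noise, one sample costs $O(\log n)$ random bits. A fresh seed for every round would cost $\log^2 n$ bits. Reusing one seed is unsafe, because later scores depend on it. Running all seeds side by side and averaging their play after every round is safe, but each average takes depth $\log n$.

We do run all seeds side by side, but average only as much as time allows. Play that is $k$ rounds old is averaged over $2^{O(k)}$ neighboring seeds in an expander. For each fixed row, this local average gives nearly the right payoff at all but a $2^{-\Omega(k)}$ fraction of the seeds. That is not yet enough. A given row may be on a shortlist for only about a $1/n$ fraction of the seeds, and these could be exactly the seeds at which its payoff is wrong.

We resolve this by using a seed $\alpha$ for the row player and a separate seed $\beta$ for the column player. The column player's actual play depends on both. However, it almost always lies in a set of $2^{O(k)}$ columns determined by $\beta$ alone. For fixed $\beta$ it is thus a low-dimensional function of $\alpha$, and expander averaging removes its dependence on $\alpha$ up to a small error in $\ell_1$. The remaining error depends only on $\beta$. It is therefore independent of which rows $\alpha$ favors.

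The containment needed at scale $k$ is supplied by the analysis at scale $2k$, and at the top scale the averaging is exact. The proof is thus an induction on the scale. There is no induction on time, and errors do not accumulate over the rounds.

\subsection{Reducing the work}

A polynomial-size circuit costs only $O(n)$ on a sampled subgame with $n^{\gamma}$ strategies, if $\gamma>0$ is a small constant. A sparse equilibrium of the subgame is good against all but an $n^{-\Omega(\gamma)}$ fraction of the strategies. Multiplying the weights of the exceptions by $n^{\Omega(\gamma)}$ and repeating a constant number of times gives Theorem~\ref{thm:pram}. The details are in Appendix~\ref{app:pram}.

\section{Preliminaries and Notation}

We write $\Delta_n$ for the set of distributions on $[n]$, $\log$ for the binary logarithm and $\ln$ for the natural one.

\begin{fact}[Circuits \cite{Vol99,Bor77}]\label{fact:circuits}
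For $b$-bit numbers, the following have logspace-uniform circuits of size $\poly(k,b)$ and depth $O(\log(kb))$: adding $k$ numbers, multiplying or comparing two numbers, and selecting one of $k$ numbers given its position in binary. A logspace-uniform circuit of size $S$ and depth $d$ can be evaluated in space $O(d+\log S)$.
\end{fact}

For a finite set $\Omega$, let $J$ be the $\Omega\times\Omega$ matrix with all entries $1/|\Omega|$.

\begin{fact}[Expanders \cite{GG81}, {\cite[Theorem 8.2]{HLW06}}]\label{fact:expander}
For every $N$ there is an $8$-regular undirected multigraph on $\mathbb{Z}_N^2$, with neighbors given by eight fixed affine maps, whose walk matrix $W$ satisfies $\|W-J\|_2\le5\sqrt2/8$.
\end{fact}

A matrix $W$ acts on a vector-valued function $f$ on $\Omega$ by $(Wf)(\alpha)=\sum_{\alpha'}W_{\alpha\alpha'}f(\alpha')$. If $W$ is doubly stochastic and $\|W-J\|_2\le\lambda$, then for uniform $\alpha$,
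\begin{equation}\label{eq:mixing}
\E\|Wf\|_1\le\E\|f\|_1
\qquad\text{and}\qquad
\E\|(W-J)f\|_2^2\le\lambda^2\,\E\|f\|_2^2 .
\end{equation}

We also use the regret bound for optimistic multiplicative weights \cite{RS13,SALS15}. Appendix~\ref{app:regret} proves it with the constants stated here.

\begin{lemma}\label{lem:regret}
Let $h^0=0$ and $h^1,\dots,h^T\in\R^n$, and let $p^t=\sm\big(\frac14(h^{t-1}+\sum_{s<t}h^s)\big)$. Then
\[
\max_i\sum_{t=1}^Th^t_i-\sum_{t=1}^T\langle p^t,h^t\rangle
\le4\ln n+\frac14\sum_{t=1}^T\|h^t-h^{t-1}\|_\infty^2-\frac12\sum_{t=2}^T\|p^t-p^{t-1}\|_1^2 .
\]
\end{lemma}

\section{Main Result}

This section proves the following two theorems.

\begin{thm}\label{thm:main}
For all $n\ge2$ and $\e\in(0,1/2]$ there is a logspace-uniform circuit of size $\poly(n/\e)$ and depth $O(\e^{-1}\log(1/\e)\log n)$ that, given $A\in[-1,1]^{n\times n}$, outputs an $\e$-equilibrium and a number within $\e$ of the value of $A$. The same output can be computed deterministically in space $O(\e^{-1}\log(1/\e)\log n)$.
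\end{thm}

\begin{thm}\label{thm:track}
Let $n\ge2$ and $q\ge32$ be powers of two, and let $T\ge1$. There is a logspace-uniform circuit of size $\poly(n,T,q)$ and depth $O(T\log q+\log n)$ with the following behavior. Its input consists of $A,B\in[-1,1]^{n\times n}$ and $c_1,\dots,c_T\in[-1,1]$, with all entries multiples of $1/q$. It outputs $\bar x^t,\bar y^t\in\Delta_n$ for $t\in[T]$ such that
\begin{equation}\label{eq:track}
\Big\|\bar x^t-\sm\Big(\sum_{s=1}^{t-1}c_sA\bar y^{t-s}\Big)\Big\|_1\le\frac{16}q,
\qquad
\Big\|\bar y^t-\sm\Big(\sum_{s=1}^{t-1}c_sB\bar x^{t-s}\Big)\Big\|_1\le\frac{16}q .
\end{equation}
\end{thm}

\begin{defn}[Parameter settings]\label{def:params}
For integers $r\ge0$ put
\[
\delta=1/q,\qquad Q_r=q^{2^r},\qquad m_r=Q_r^6 .
\]
Let $R\ge0$ be the least integer with $Q_R\ge nT$, and let $N=2m_Rn$. Partition the positive integers, which we call \emph{lags}, into the blocks
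\[
\Gamma_r=\{s:2^r\le s<2^{r+1}\}\quad(0\le r<R),\qquad\Gamma_R=\{s:s\ge2^R\}.
\]
\end{defn}

Note that $Q_{r+1}=Q_r^2$, that $Q_R\le\max\{q,(nT)^2\}$, and that $N\le 2Q_R^7$ is a power of two.

Section~\ref{sec:alg} describes the algorithm, and Section~\ref{sec:good} defines the nodes at which it behaves well. Section~\ref{sec:shortlist} analyzes the shortlists at such nodes, and Section~\ref{sec:most} shows that almost all nodes are of this kind. Section~\ref{sec:circuit} builds the circuit. Section~\ref{sec:final} completes both proofs.

\subsection{The algorithm}\label{sec:alg}

\paragraph{Clones.} Replace each pure strategy of each player by $2m_R$ identical clones. Until Section~\ref{sec:final}, $A$ and $B$ denote the resulting $N\times N$ matrices. The softmax distributions in \eqref{eq:track} give equal mass to the clones of a strategy, so each of their coordinates is at most $1/(2m_R)$. Summing over clones turns them into the corresponding distributions for the original matrices, and it does not increase $\ell_1$ distances. It therefore suffices to prove \eqref{eq:track} for the cloned matrices.

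\paragraph{Seeds.} Identify $[N]$ with the field $\mathbb{F}_N$, and let $\Omega=\mathbb{F}_N^2$. For $\alpha=(a,b)\in\Omega$ and $i\in[N]$, read $ai+b$ as an integer in $[N]$ and divide it by $N$. Call the result $U_\alpha(i)$. For uniform $\alpha$, the values $U_\alpha(i)$ are pairwise independent and uniform on $\{1/N,2/N,\dots,1\}$. The \emph{noise} $g_\alpha(i)$ is a multiple of $1/q$ with
\[
|g_\alpha(i)-\ln(1/U_\alpha(i))|\le\delta .
\]

\paragraph{Averaging.} Identify $\Omega$ with $\mathbb{Z}_N^2$ as a set. For $r<R$, let $W_r$ be the $(78\log Q_r)$-th power of the walk matrix in Fact~\ref{fact:expander}. Since $(5\sqrt2/8)^6<1/2$, this is the walk matrix of a $Q_r^{234}$-regular multigraph, and
\begin{equation}\label{eq:lambda}
\|W_r-J\|_2\le Q_r^{-13}.
\end{equation}
Let $W_R=J$. A \emph{node} is a pair $v=(\alpha,\beta)\in\Omega^2$, and $\mathcal W_r=W_r\otimes W_r$ acts on functions of nodes.

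\paragraph{Play.} In round $t$, every node $v$ computes distributions $x^t(v),y^t(v)\in\Delta_N$. The first is computed by Algorithm~\ref{alg:shortlist}. The second is computed in the same way, with $B$, $g_\beta$ and $x^{t-s}$ in place of $A$, $g_\alpha$ and $y^{t-s}$. Sums over lags are always restricted to $s<t$.

\begin{algorithm}[H]
\caption{\textsc{Shortlist}$(v,t)$ for the row player, where $v=(\alpha,\beta)$}\label{alg:shortlist}
\begin{algorithmic}[1]
\State $L_{R+1}\gets[N]$ and $z_{R+1}\gets g_\alpha$
\For{$r=R$ down to $0$}
\State $z_r\gets z_{r+1}+\sum_{s\in\Gamma_r}c_s\,A\,(\mathcal W_r\,y^{t-s})(v)$ \Comment{add a more recent block of play}
\State $L_r\gets$ the $m_r$ elements of $L_{r+1}$ with largest $z_r$ \Comment{ties go to the smaller index}
\EndFor
\State \Return $x^t(v)\gets$ the uniform distribution on $L_0$
\end{algorithmic}
\end{algorithm}

The outputs are the averages over all nodes,
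\[
\bar x^t=\E_v\,x^t(v),\qquad\bar y^t=\E_v\,y^t(v).
\]
The algorithm is deterministic. All probabilities below refer to a uniformly random node, and $\bar x^t,\bar y^t$ are fixed vectors.

\subsection{Ideal lists and good nodes}\label{sec:good}

Fix a round $t$. We give the definitions for the row player. Those for the column player are obtained by exchanging $(A,\alpha,x)$ with $(B,\beta,y)$. Let
\[
u=\sum_{s}c_sA\bar y^{t-s},\qquad Z=\sum_ie^{u_i},\qquad\pi=\sm(u).
\]
Thus $\pi$ is the distribution that $\bar x^t$ should approximate.

\begin{defn}[Ideal lists]
The \emph{priority} of $i\in[N]$ is $\rho(i)=\ln(\pi_i/U_\alpha(i))$. For $\kappa>0$, let
\[
I_\alpha(\kappa)=\{i:\rho(i)\ge-\ln\kappa\}=\{i:U_\alpha(i)\le\kappa\pi_i\}.
\]
\end{defn}

The ideal lists grow with $\kappa$. Unlike the actual lists $L_r$, they do not depend on $\beta$. For every $\kappa>0$,
\begin{equation}\label{eq:inclusion}
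\Pr[i\in I_\alpha(\kappa)]\le\kappa\pi_i,\qquad\text{and hence}\qquad\E|I_\alpha(\kappa)|\le\kappa .
\end{equation}
The error caused by averaging block $r$ only locally is the vector
\[
d_r=\sum_{s\in\Gamma_r}c_s\,A\big((\mathcal W_r\,y^{t-s})(v)-\bar y^{t-s}\big).
\]
We have $d_R=0$. Unwinding Algorithm~\ref{alg:shortlist} gives
\begin{equation}\label{eq:score}
z_r(i)-\ln Z-\rho(i)=\big(g_\alpha(i)-\ln(1/U_\alpha(i))\big)+\sum_{l=r}^Rd_l(i)-\sum_{s<2^r}c_s(A\bar y^{t-s})_i .
\end{equation}

\begin{defn}[Good node]\label{def:good}
A node is \emph{$r$-good}, for the given player and round, if the following hold for every $l$ with $r\le l\le R$.
\begin{enumerate}[label=(\textbf{\arabic*})]
\item (Ideal lists have the right size.) $\ |I_\alpha(m_l/(1+\delta))|\le m_l\le|I_\alpha((1+\delta)m_l)|$.
\item (Local averages are accurate on them.) $\ |d_l(i)|\le1/Q_l$ for all $i\in I_\alpha(Q_l^{14})$.
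\end{enumerate}
\end{defn}

\subsection{Analysis of \textsc{Shortlist} (Algorithm~\ref{alg:shortlist})}\label{sec:shortlist}

At a good node, each actual list lies between two ideal lists. Put
\[
b_r=2^r-1+3\delta,\qquad\Lambda_r=(1+\delta)e^{2b_r}.
\]
Then $\Lambda_0\le e^{7\delta}$, and $\Lambda_r\le e^{2^{r+1}}\le Q_r$ for every $r$.

\begin{lemma}\label{lem:sandwich}
If $v$ is $r$-good, then $I_\alpha(m_r/\Lambda_r)\subseteq L_r\subseteq I_\alpha(\Lambda_rm_r)$. In particular, $I_\alpha(Q_r^5)\subseteq L_r\subseteq I_\alpha(Q_r^7)$.
\end{lemma}

\begin{proof}
We use downward induction on $r$. Write $I^+=I_\alpha((1+\delta)m_r)$ and $I^-=I_\alpha(m_r/(1+\delta))$. We first show that
\begin{equation}\label{eq:close}
I^+\subseteq L_{r+1},\qquad\text{and}\qquad|z_r(i)-\ln Z-\rho(i)|\le b_r\ \text{ for all }i\in L_{r+1}.
\end{equation}
On the right side of \eqref{eq:score}, the first term is at most $\delta$ in absolute value and the last is at most $2^r-1$. So for the second statement it suffices to bound the middle term by $2\delta$.

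If $r=R$, then $L_{r+1}=[N]$ and the middle term is zero. If $r<R$, then $v$ is also $(r+1)$-good, and induction gives
\[
I^+\subseteq I_\alpha(Q_r^{10})\subseteq L_{r+1}\subseteq I_\alpha(Q_r^{14}).
\]
Condition (\textbf{2}) therefore applies to every $i\in L_{r+1}$ at every level $l\ge r$. The middle term is at most $\sum_l1/Q_l\le2\delta$, which proves \eqref{eq:close}.

By \eqref{eq:close} and the choice of $L_r$,
\begin{equation}\label{eq:order}
\rho(i)\ge\rho(i')-2b_r\qquad\text{whenever }i\in L_r\text{ and }i'\in L_{r+1}\setminus L_r .
\end{equation}

\paragraph{The upper inclusion.} Let $i\in L_r$. If $i\in I^+$, we are done. Otherwise, since $|I^+|\ge m_r=|L_r|$, some $i'\in I^+$ is missing from $L_r$. Then \eqref{eq:order} gives $\rho(i)\ge-\ln((1+\delta)m_r)-2b_r=-\ln(\Lambda_rm_r)$.

\paragraph{The lower inclusion.} Suppose that some $i'\in I_\alpha(m_r/\Lambda_r)$ is missing from $L_r$. It belongs to $I^+\subseteq L_{r+1}$. By \eqref{eq:order}, every $i\in L_r$ has $\rho(i)\ge-\ln(m_r/\Lambda_r)-2b_r=-\ln(m_r/(1+\delta))$. Hence $I^-$ contains $L_r\cup\{i'\}$, which has $m_r+1$ elements. This contradicts condition (\textbf{1}).
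\end{proof}

\subsection{Almost all nodes are good}\label{sec:most}

We treat the two conditions of Definition~\ref{def:good} in turn.

\begin{lemma}\label{lem:count}
For each $l\le R$, condition \textup{(\textbf{1})} fails at level $l$ with probability at most $6Q_l^{-4}$.
\end{lemma}

\begin{proof}
Let $\kappa\le2m_R$. Cloning ensures that $\kappa\pi_i\le1$, so $\Pr[i\in I_\alpha(\kappa)]\ge\kappa\pi_i-1/N$. Together with \eqref{eq:inclusion}, this shows that $|I_\alpha(\kappa)|$ has mean in $[\kappa-1,\kappa]$. By pairwise independence its variance is at most $\kappa$.

Write $m=m_l$. If $|I_\alpha((1+\delta)m)|\le m-1$, then this size is at least $\delta m$ below its mean. If $|I_\alpha(m/(1+\delta))|>m$, then this size is at least $\delta m/2$ above its mean. By Chebyshev's inequality, the total probability is at most
\[
\frac{2m}{(\delta m)^2}+\frac{m}{(\delta m/2)^2}=\frac{6q^2}{Q_l^6}\le6Q_l^{-4}.\qedhere
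\]
\end{proof}

The next lemma is the reason for using two seeds. It splits the averaging error into a part that is small against all rows simultaneously and a part that does not depend on $\alpha$.

\begin{lemma}[Averaging over two seeds]\label{lem:two}
Let $y:\Omega^2\to\Delta_N$ have mean $\bar y$, and let $W$ be doubly stochastic with $\|W-J\|_2\le\lambda$. Suppose that there are sets $K_\beta\subseteq[N]$ with
\[
\E|K_\beta|\le\kappa\qquad\text{and}\qquad\Pr[\supp y(\alpha,\beta)\not\subseteq K_\beta]\le\phi .
\]
Then $((W\otimes W)y)(\alpha,\beta)-\bar y=f_1(\alpha,\beta)+f_2(\beta)$, where
\[
\E\|f_1\|_1\le2\phi+\lambda\sqrt\kappa
\qquad\text{and}\qquad
\E\langle a,f_2\rangle^2\le\lambda^2\ \text{ for every }a\in[-1,1]^N .
\]
\end{lemma}

\begin{proof}
We have $W\otimes W-J\otimes J=(W-J)\otimes W+J\otimes(W-J)$. Let $f_1$ and $f_2$ be the results of applying the two summands to $y$. The function $f_2$ does not depend on $\alpha$.

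\paragraph{Bounding $f_1$.} Since $f_1=(\Id\otimes W)((W-J)\otimes\Id)y$, by \eqref{eq:mixing} it suffices to bound $\E\|((W-J)\otimes\Id)y\|_1$. Write $y=y'+y''$, where $y'(\alpha,\beta)$ is the restriction of $y(\alpha,\beta)$ to $K_\beta$. The contribution of $y''$ is at most $2\,\E\|y''\|_1\le2\phi$.

For fixed $\beta$, all values of $(W-J)\,y'(\cdot,\beta)$ are supported on $K_\beta$. Cauchy--Schwarz, \eqref{eq:mixing} and $\|y'\|_2\le1$ give
\[
\E_\alpha\|(W-J)\,y'(\cdot,\beta)\|_1\le\sqrt{|K_\beta|}\,\Big(\E_\alpha\|(W-J)\,y'(\cdot,\beta)\|_2^2\Big)^{1/2}\le\lambda\sqrt{|K_\beta|}.
\]
By concavity, the average over $\beta$ is at most $\lambda\sqrt\kappa$.

\paragraph{Bounding $f_2$.} We have $\langle a,f_2\rangle=(W-J)\psi$, where $\psi(\beta)=\E_\alpha\langle a,y(\alpha,\beta)\rangle\in[-1,1]$. Apply \eqref{eq:mixing}.
\end{proof}

\begin{lemma}\label{lem:good}
For every $r\le R$, every round and both players, a random node fails to be $r$-good with probability at most $Q_r^{-3}$.
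\end{lemma}

\begin{proof}
We use downward induction on $r$, for all rounds and both players at once. For $r=R$, condition (\textbf{2}) always holds because $d_R=0$, and Lemma~\ref{lem:count} gives the claim.

Let $r<R$ and write $Q=Q_r$. By symmetry, consider the row player in round $t$. A node fails to be $(r+1)$-good with probability at most $Q^{-6}$, and condition (\textbf{1}) fails at level $r$ with probability at most $6Q^{-4}$. It remains to consider condition (\textbf{2}) at level $r$.

Fix a lag $s\in\Gamma_r$ with $s<t$. Let $K_\beta$ be the column player's ideal list in round $t-s$ with parameter $Q_{r+1}^7=Q^{14}$. It depends only on $\beta$, and $\E|K_\beta|\le Q^{14}$ by \eqref{eq:inclusion}. The support of $y^{t-s}(v)$ is contained in the column player's list $L_{r+1}$ of that round. By Lemma~\ref{lem:sandwich} and the induction hypothesis, this list is contained in $K_\beta$ except with probability $Q^{-6}$. So Lemma~\ref{lem:two} applies with $\phi=Q^{-6}$, $\kappa=Q^{14}$ and, by \eqref{eq:lambda}, $\lambda=Q^{-13}$. It yields functions $f_1^s$ and $f_2^s$ with
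\[
\E\|f_1^s\|_1\le3Q^{-6}\qquad\text{and}\qquad\E(Af_2^s)_i^2\le Q^{-26}\ \text{ for all }i .
\]
For every $i$ we have $|d_r(i)|\le X+Y_i$, where
\[
X=\sum_{s\in\Gamma_r}\|f_1^s(\alpha,\beta)\|_1,\qquad Y_i=\sum_{s\in\Gamma_r}|(Af_2^s(\beta))_i| .
\]
Each sum has at most $2^r\le Q$ terms. Hence $\E X\le3Q^{-5}$ and $\E Y_i^2\le Q^{-24}$, and Markov's inequality gives
\[
\Pr\Big[X>\frac1{2Q}\Big]\le6Q^{-4},\qquad\Pr\Big[Y_i>\frac1{2Q}\Big]\le4Q^{-22}.
\]
The variable $Y_i$ depends only on $\beta$, whereas the row player's list $I_\alpha(Q^{14})$ depends only on $\alpha$. They are independent, so \eqref{eq:inclusion} gives
\[
\Pr\Big[\exists\,i\in I_\alpha(Q^{14}):Y_i>\frac1{2Q}\Big]\le\sum_iQ^{14}\pi_i\cdot4Q^{-22}=4Q^{-8}.
\]
The total failure probability is at most $Q^{-6}+6Q^{-4}+6Q^{-4}+4Q^{-8}\le13Q^{-4}\le Q^{-3}$, since $Q\ge32$.
\end{proof}

\subsection{Implementation as a circuit}\label{sec:circuit}

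\begin{lemma}\label{lem:circuit}
All the vectors $\bar x^t,\bar y^t$ can be computed exactly by a logspace-uniform circuit of size $Q_R^{O(1)}$ and depth $O(T\log q+\log Q_R)$.
\end{lemma}

\begin{proof}
A \emph{job} $\xi$ consists of a player, a node and a round. Its \emph{stage $r$} is iteration $r$ of Algorithm~\ref{alg:shortlist}. Lists are ordered by increasing index, and we refer to their elements by position. We show that stage $r$ has depth $O(\log Q_r)$, and then schedule the stages.

\paragraph{Stored data.} Let $\gamma_r=Q_r^{-476}$. For $r\ge1$, let $\tau_r(\Delta)$ be obtained by rounding $\Delta$ down to a multiple of $\gamma_{r-1}$ and then clipping it to $[-2^{r+1},2^{r+1}]$. Stage $r$ produces the following tables. The last two are needed only for $r\ge1$.
\begin{itemize}
\item $P_r(\xi)$ gives, for each element of $L_r(\xi)$, its position in $L_{r+1}(\xi)$.
\item $D_r(\xi)$ gives $\tau_r(z_r(i)-z_r(i'))$ for each pair $i,i'\in L_r(\xi)$.
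\item $M_r(\xi,\xi')$, for each job $\xi'$ of the other player, is the submatrix of the payoff matrix of $\xi$'s player with rows $L_r(\xi)$ and columns $L_r(\xi')$.
\end{itemize}
Each table has $Q_r^{O(1)}$ entries of $O(\log Q_r)$ bits.

\paragraph{Stage $r<R$.} Let $\xi$ be a job at node $v$ in round $t$. Its stage $r$ involves the other player's jobs $\xi'$ in the rounds $t-s$, for $s\in\Gamma_r$, at the $Q_r^{468}$ neighbors of $v$ under $\mathcal W_r$, counted with multiplicity. These jobs are known in advance, so their tables are wired directly to the stage. It performs five steps.
\begin{enumerate}
\item For each such $\xi'$, find the positions of $L_0(\xi')$ within $L_{r+1}(\xi')$ by following $P_0(\xi'),\dots,P_r(\xi')$. The depth is $O(\sum_{l\le r}\log Q_l)=O(\log Q_r)$.
\item For each $i\in L_{r+1}(\xi)$, compute $w_i=z_r(i)-z_{r+1}(i)$ exactly from the tables $M_{r+1}(\xi,\xi')$. This number is a sum of $Q_r^{O(1)}$ products of a coefficient $c_s$ and a payoff, divided by $m_0Q_r^{468}$, a power of two. It is a multiple of $\gamma_r$, and $|w_i|\le2^r$.
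\item For each pair $i,i'\in L_{r+1}(\xi)$, compute $\Delta'=D_{r+1}(i,i')+w_i-w_{i'}$. Use it in place of $\Delta=z_r(i)-z_r(i')$ to decide whether $\Delta\ge0$ and, if $r\ge1$, to compute $\tau_r(\Delta)$.
\item From these comparisons, compute the rank of each element by counting, and mark the best $m_r$. Counting marked predecessors gives $P_r(\xi)$, and then $D_r(\xi)$ is obtained by selection.
\item For each job $\xi'$ of the other player in a round at most $t$, select $M_r(\xi,\xi')$ and $M_r(\xi',\xi)$ from the tables of level $r+1$, using $P_r(\xi)$ and $P_r(\xi')$.
\end{enumerate}

To justify step 3, note that $w_i-w_{i'}$ is a multiple of $\gamma_r$ of absolute value at most $2^{r+1}$. If the entry $D_{r+1}(i,i')$ was not clipped, then $\Delta'$ is $\Delta$ rounded down to a multiple of $\gamma_r$. This preserves the test $\Delta\ge0$. It also preserves $\tau_r$, because $\gamma_{r-1}$ is a multiple of $\gamma_r$. If the entry was clipped, at $\pm2^{r+2}$, then $\Delta$ and $\Delta'$ are both at least $2^{r+1}$ or both at most $-2^{r+1}$. Again the test and $\tau_r$ agree.

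By Fact~\ref{fact:circuits}, each step has depth $O(\log Q_r)$. Step 5 consists of many separate selections, which run in parallel.

\paragraph{Stage $R$.} Here $L_{R+1}=[N]$, the tables $M_{R+1}$ are the input matrices, and the noise is hard-wired. The average runs over all $N^4$ nodes and up to $T$ lags. Since $N,T\le Q_R^{O(1)}$, steps 1 and 2 compute $z_R$ exactly in depth $O(\log Q_R)$. We then use the exact differences in step 3 and continue as before.

\paragraph{Schedule.} We have $\log Q_r=2^r\log q$. So there is an even integer $\ell=O(\log q)$ such that every stage $r$ has depth at most $2^{r-1}\ell$. Start stage $r$ of all jobs in round $t$ at depth
\[
\theta(t,r)=(t+2^R-2^r)\,\ell .
\]
For $r\ge1$ this stage ends by $\theta(t,r-1)$, and stage $0$ ends by $(t+2^R)\ell$. We check that all inputs are ready in time.
\begin{itemize}
\item The tables $D_{r+1}$ and $M_{r+1}$ come from stage $r+1$ of round $t$, which ends by $\theta(t,r)$.
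\item The pointers in step 1 come from rounds $t-s$ with $s\ge2^r$. These rounds end by $(t-s+2^R)\ell\le\theta(t,r)$.
\item The table $P_r(\xi')$ in step 5 comes from step 4 of a stage $r$ that started no later than $\theta(t,r)$.
\end{itemize}
All jobs therefore end by depth $(T+2^R)\ell=O(T\log q+\log Q_R)$. Finally, we follow the pointers to recover the lists $L_0$, and count how often each strategy occurs in them. This gives $\bar x^t$ and $\bar y^t$ in additional depth $O(\log Q_R)$.

\paragraph{Size and uniformity.} There are $2TN^4$ jobs, so the size is $Q_R^{O(1)}$. The circuit consists of the standard circuits of Fact~\ref{fact:circuits}, indexed by tuples of $O(\log Q_R)$ bits. Printing it also requires arithmetic in $\mathbb{F}_N$, the noise values, and the endpoints of expander walks of length $O(\log Q_R)$. An irreducible polynomial can be found by exhaustive search, the logarithms in the noise can be approximated by Riemann sums, and the walks can be followed step by step. All of this takes space $O(\log Q_R)$.
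\end{proof}

\subsection{Proof of Theorems~\ref{thm:track} and~\ref{thm:main}}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:track}]
The bounds on size and depth follow from Lemma~\ref{lem:circuit} and $Q_R\le\max\{q,(nT)^2\}$. Summing over clones adds depth $O(\log Q_R)$.

Fix a round and consider the row player. At a $0$-good node, Lemma~\ref{lem:sandwich} shows that $x^t(v)$ is coordinatewise at most $1/m_0$ times the indicator vector of $I_\alpha(\Lambda_0m_0)$. By \eqref{eq:inclusion}, the good nodes therefore contribute at most $\Lambda_0\pi_i$ to $\bar x_i^t$. By Lemma~\ref{lem:good}, the other nodes contribute total mass at most $q^{-3}$. Both $\bar x^t$ and $\pi$ are distributions, so
\[
\|\bar x^t-\pi\|_1=2\sum_i\max\{\bar x_i^t-\pi_i,0\}\le2\big(e^{7\delta}-1+q^{-3}\big)\le16/q ,
\]
where the last step uses $q\ge32$. The argument for the column player is the same.
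\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By repeating strategies we may assume that $n$ is a power of two, and by decreasing $\e$ by at most half we may assume that $1/\e$ is one too. Let $q=256/\e$, and let $T$ be the least power of two that is at least $18\e^{-1}\log n$. Round the entries of $A$ toward zero to multiples of $1/q$. This changes every gap by at most $2/q$ and the value by at most $1/q$. From now on $A$ is the rounded $n\times n$ matrix.

Apply Theorem~\ref{thm:track} with $B=-A^\top$, $c_1=1/2$ and $c_s=1/4$ for $s\ge2$. Output
\[
x=\frac1T\sum_t\bar x^t,\qquad y=\frac1T\sum_t\bar y^t,\qquad\text{and}\qquad\max_i\,(Ay)_i .
\]
The size and depth are as claimed, and Fact~\ref{fact:circuits} gives the space bound.

Let $p^t$ and $\tilde p^t$ be the two softmax distributions in \eqref{eq:track}, and let $\mu=16/q=\e/16$. These are exactly the distributions of Lemma~\ref{lem:regret} for the payoff vectors $h^t=A\bar y^t$ and $\tilde h^t=-A^\top\bar x^t$. We have $\|h^1\|_\infty\le1$, and for $t\ge2$,
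\[
\|h^t-h^{t-1}\|_\infty^2\le\big(\|\tilde p^t-\tilde p^{t-1}\|_1+2\mu\big)^2\le2\|\tilde p^t-\tilde p^{t-1}\|_1^2+8\mu^2 .
\]
The same holds with the players exchanged. When we add the two instances of Lemma~\ref{lem:regret}, the terms involving consecutive distributions cancel, leaving
\[
T\gap(x,y)-\sum_{t=1}^T\big(\langle p^t,h^t\rangle+\langle\tilde p^t,\tilde h^t\rangle\big)\le8\ln n+\tfrac12+4\mu^2T .
\]
Since $\langle\bar x^t,h^t\rangle+\langle\bar y^t,\tilde h^t\rangle=0$, each summand on the left is at most $2\mu$. Therefore
\[
\gap(x,y)\le\frac{8\ln n+1}T+2\mu+4\mu^2\le\frac\e2+\frac\e4 .
\]
The value of the rounded game lies between $\min_j(A^\top x)_j$ and $\max_i(Ay)_i$. Accounting for the rounding proves both guarantees.
\end{proof}

\begin{remark}[Optimality]
For $b\in\{0,1\}^n$, the game $A_{ij}=2b_i-1$ has value $-1$ if $b=0$ and value $1$ otherwise. The sign of a $\frac12$-approximation to the value thus depends on all $n$ rows. Any circuit computing it has depth at least $\log n$, so for fixed $\e$ the depth in Theorem~\ref{thm:main} is optimal up to a constant factor.
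\end{remark}

\appendix

\section{The optimistic regret bound (Proof of Lemma~\ref{lem:regret})}\label{app:regret}

Let $\eta=1/4$, let $F(u)=\ln\sum_ie^{u_i}$, and let $\mathcal H$ denote entropy. For all $p\in\Delta_n$ and $u\in\R^n$,
\begin{equation}\label{eq:gibbs}
F(u)=\langle p,u\rangle+\mathcal H(p)+\KL(p\,\|\sm(u)).
\end{equation}
Put $H^t=\eta\sum_{s\le t}h^s$, $G^t=H^{t-1}+\eta h^{t-1}$ and $w^t=\sm(H^t)$, so that $p^t=\sm(G^t)$. Applying \eqref{eq:gibbs} with $p=w^t$ and then with $p=p^t$ gives
\begin{align*}
F(H^t)-F(G^t)&=\eta\langle w^t,h^t-h^{t-1}\rangle-\KL(w^t\|p^t),\\
F(G^t)-F(H^{t-1})&=\eta\langle p^t,h^{t-1}\rangle-\KL(p^t\|w^{t-1}).
\end{align*}
Let $a_t=\|w^t-p^t\|_1$ and $b_t=\|p^t-w^{t-1}\|_1$. Adding the two identities and using Pinsker's inequality,
\begin{align*}
F(H^t)-F(H^{t-1})&\le\eta\langle p^t,h^t\rangle+\eta a_t\|h^t-h^{t-1}\|_\infty-\tfrac12(a_t^2+b_t^2)\\
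&\le\eta\langle p^t,h^t\rangle+\eta^2\|h^t-h^{t-1}\|_\infty^2-\tfrac14(a_t^2+b_t^2).
\end{align*}
Now sum over $t$. We have $F(H^0)=\ln n$ and $F(H^T)\ge\eta\max_i\sum_th_i^t$, and $\|p^t-p^{t-1}\|_1^2\le2(b_t^2+a_{t-1}^2)$ for $t\ge2$. Dividing by $\eta$ gives the lemma. \qed

\section{Optimal time with $O(n\log n)$ work (Proof of Theorem~\ref{thm:pram})}\label{app:pram}

The PRAM has words of $O(\log n)$ bits and can draw a uniform integer from a given range. All constants in this section may depend on $\e$. We assume that $n$ is large, since Theorem~\ref{thm:main} handles bounded $n$ directly.

A function computable in logarithmic space can be computed in logarithmic time on an EREW PRAM with polynomially many processors. Indeed, the configurations of a clocked machine form a forest, and the root of the initial configuration is found by an Euler tour and list ranking \cite{KR90}.

Let $\e'=\e/8$. Payoffs are rounded to within $\e'/2$ as they are read, which changes gaps by at most $\e'$. By Theorem~\ref{thm:main}, there is a constant $C\ge2$ such that an $\e'$-equilibrium of an $m\times m$ game can be found in EREW time $O(\log m)$ with $O(m^C)$ processors. Let $\sigma$ be the largest power of two with $\sigma^{2C}\le n$. Put
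\[
k=\lceil8\ln n/\e'^2\rceil,\qquad\Phi=\lceil8C/\e'\rceil .
\]

\begin{algorithm}[H]
\caption{\textsc{SampleAndReweight}$(A)$}
\begin{algorithmic}[1]
\State Give every row and every column weight $1$
\For{$\Phi$ phases}
\State Independently draw $\sigma^2$ rows $S$ and $\sigma^2$ columns $S'$ in proportion to their weights
\State Find an $\e'$-equilibrium of the subgame $S\times S'$
\State Let $x,y$ be the empirical distributions of $k$ samples from each of its two strategies
\State $a\gets\max_{i\in S}(Ay)_i$ and $b\gets\min_{j\in S'}(A^\top x)_j$
\State Multiply by $\sigma$ the weight of each row $i$ with $(Ay)_i>a$ and each column $j$ with $(A^\top x)_j<b$
\EndFor
\State \Return the averages $\bar x,\bar y$ of $x,y$ over the phases
\end{algorithmic}
\end{algorithm}

\paragraph{One phase.} By Hoeffding's inequality and a union bound over $S$ and $S'$, we have $a-b\le3\e'$ except with probability $2n^{-3}$.

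Next, condition on the earlier phases and on $S'$. There are at most $\sigma^{2k}$ possible values of $y$. For each of them, order the rows by decreasing $(Ay)_i$, and take the shortest prefix that holds at least a $1/\sigma$ fraction of the weight. The sample $S$ misses this prefix with probability at most $(1-1/\sigma)^{\sigma^2}\le e^{-\sigma}$. Since $\sigma^{2k}e^{-\sigma}\le n^{-3}$, it hits all these prefixes except with probability $n^{-3}$.

In that case the rows with $(Ay)_i>a$ lie in a shorter prefix, so they hold less than a $1/\sigma$ fraction of the weight. The total row weight then at most doubles. The same argument applies to the columns. With probability at least $1-1/n$, all of these events hold in every phase.

\paragraph{Correctness.} If a row is reweighted $f$ times, then $\sigma^f\le2^\Phi n$. For large $n$ we have $\log\sigma\ge(\log n)/(4C)$, so
\[
\frac f\Phi\le\frac1{\log\sigma}+\frac{4C}\Phi\le\e' .
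\]
Let $\bar a$ and $\bar b$ be the averages of $a$ and $b$. In a phase where row $i$ is not reweighted we have $(Ay)_i\le a$, and in every phase $(Ay)_i\le a+2$. Hence $(A\bar y)_i\le\bar a+2\e'$ for all $i$. Likewise $(A^\top\bar x)_j\ge\bar b-2\e'$ for all $j$. The gap is at most $7\e'$ for the rounded payoffs, and at most $\e$ for the original ones.

\paragraph{Running time.} There are $O(1)$ phases, and all weights are at most $\sigma^\Phi=n^{O(1)}$. To draw samples, compute prefix sums of the weights and sort them together with the random thresholds. To read the $\sigma^4\le n$ entries of the subgame, merge repeated requests by sorting. Both tasks take time $O(\log n)$ on $O(n)$ EREW processors \cite{Col88,KR90}. Solving the subgame takes time $O(\log n)$ on $O(\sigma^{2C})=O(n)$ processors.

To compute $Ay$, broadcast the at most $k$ columns in the support of $y$, with their multiplicities, through a pipelined binary tree. Processor $i$ then reads the corresponding entries of row $i$. This takes time $O(k+\log n)=O(\log n)$, and $A^\top x$ is computed in the same way. \qed

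\section{Consequences (Proof of Corollary~\ref{cor:apps})}

\paragraph{Proving (1).} Let $\omega=O(1)$ bound the numbers $|C_{ij}-b_i|$, and put $A_{ij}=(C_{ij}-b_i)/\omega$. Feasibility means that this game has value at most $0$. The column strategy $y$ of an $(\e/\omega)$-equilibrium therefore satisfies $(Cy)_i-b_i=\omega(Ay)_i\le\e$ for all $i$.

\paragraph{Proving (2).} We use the reduction of Hart and Schmeidler \cite{HS89}. Form a zero-sum game whose columns are the action profiles $a$, and whose rows are pairs $(p,a')$ of a player $p$ and an action $a'$ of that player. The entry is the gain $u_p(a',a_{-p})-u_p(a)$ from deviating to $a'$. This matrix has size polynomial in the normal form. Its value is at most $0$, as witnessed by any Nash equilibrium. So under the column strategy of an $\e$-equilibrium, no fixed deviation gains more than $\e$. This is the definition of an $\e$-coarse correlated equilibrium.

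\paragraph{Proving (3).} Run the logarithmic-space algorithm of Theorem~\ref{thm:main} with $n=2^\ell$, and recompute each payoff whenever it is read. The algorithm and the payoff computation each use space $O(\ell)$. \qed

\end{document}
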